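\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks,citecolor=cyan]{hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\cH{\mathscr{H}}
\def\ve{\varepsilon}
\def\lec{\lesssim}
\def\gec{\gtrsim}
\def\grad{\nabla}
\renewcommand{\d}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Roman{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Harmonic Measure and Exterior Segments]{Harmonic Measure and Exterior Segments: the Jones--Wolff, Makarov and Riesz Theorems in Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
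Planar harmonic measure always lives on a set of $\sigma$-finite length. For simply connected domains it has dimension one, and it is equivalent to length if the boundary is a rectifiable Jordan curve. All three statements are known to fail in $\R^3$, even for two-sided NTA domains. We recover them for domains in $\R^3$ that are star-shaped or are locally bounded by graphs of continuous functions. Harmonic measure on every such domain is carried by a set of $\sigma$-finite area. If the domain is also two-sided NTA, then Makarov's law of the iterated logarithm holds, and finiteness of the area (equivalently, of the square sum of $\beta$-numbers) implies that harmonic measure and area are mutually absolutely continuous. These results follow from theorems in $\R^{d+1}$ about boundary points that have an exterior $(d-1)$-simplex parallel to a given plane. The number $d-1$ cannot be lowered.
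\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\Omega\subseteq\R^{d+1}$ be a domain with harmonic measure $\omega$. We are interested in geometric conditions under which $\omega$ behaves like a $d$-dimensional measure.

When $d=1$ there are three classical answers. For every domain, $\omega$ has dimension at most one (Jones and Wolff \cite{JW88}), and in fact it is carried by a set of $\sigma$-finite length (Wolff \cite{Wol93}). If $\Omega$ is simply connected, Makarov \cite{Mak85} proved that $\omega$ is absolutely continuous with respect to the Hausdorff measure with gauge $r\varphi_C(r)$, where $C$ is an absolute constant and
\[
\varphi_C(r)=\exp\Big(C\sqrt{\log\tfrac1r\,\log\log\log\tfrac1r}\Big).
\]
Finally, if $\d\Omega$ is a Jordan curve of finite length, then $\omega$ and length have the same null sets, by the theorem of F. and M. Riesz. See \cite{GM} for all of this.

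None of these theorems holds for $d\geq2$. Wolff \cite{Wol95} built snowflakes in $\R^3$ whose harmonic measures have dimension larger than two, and others where it is smaller than two. Such examples can be taken to be two-sided NTA \cite{LVV05}. Bourgain \cite{Bou87} showed that the dimension is always less than $d+1$. The best general bounds are due to Colbrook and Sadeghi \cite{CS26} and to Badger and Jain \cite{BJ26}; in $\R^3$ the dimension is less than $2+\frac4{49}$.

For absolute continuity, the natural substitute for finite length comes from the traveling salesman theorem. If $\Omega$ is a bounded NTA domain with Green's function $G$, then by work of Azzam and Schul \cite{AS18} and Azzam \cite{Azz19},
\begin{equation}\label{e:tst}
\begin{split}
\cH^d(\d\Omega)&\sim(\diam\d\Omega)^d+\sum_Q\beta_{\d\Omega}^{d,2}(3B_Q)^2\ell(Q)^d\\
&\sim(\diam\d\Omega)^d+\int_{\Omega\setminus B_\Omega}\Big|\frac{\grad^2G}{G}\Big|^2\dist(\cdot,\d\Omega)^3 .
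\end{split}
\end{equation}
Here the sum is over the Christ--David cubes of $\d\Omega$, and $B_\Omega$ is a corkscrew ball about the pole. When these quantities are finite, $\cH^d|_{\d\Omega}\ll\omega$ by a theorem of Badger \cite{Bad12}, and $\omega$ has a corona decomposition \cite{Azz19}. Nevertheless, Azzam, Mourgoglou and Tolsa \cite{AMT17} showed that $\omega$ can have a singular part, even when $\Omega$ is Reifenberg flat.

In the positive direction, $\omega$ is equivalent to surface measure on Lipschitz domains \cite{Dah77}, on $\mathrm{BMO}_1$ domains \cite{JK82}, and on chord-arc domains \cite{DJ90,Sem90}. In all these cases the boundary is Ahlfors regular. We show that in $\R^3$ the planar theory survives if the boundary is a graph, with no assumption on its size or its modulus of continuity.

\subsection{Main Results}
Throughout, $d\geq2$.

\begin{definition}
Given a $(d-1)$-dimensional subspace $V\subseteq\R^{d+1}$, let $S_V$ be the set of $\zeta\in\d\Omega$ such that $\Omega^c$ contains a nondegenerate $(d-1)$-simplex that is parallel to $V$ and has $\zeta$ as a vertex. If $d=2$ and $o\in\R^3$, let $S_o$ be the set of $\zeta\in\d\Omega\setminus\{o\}$ such that $\Omega^c$ contains a nondegenerate segment that ends at $\zeta$ and lies on the line through $o$ and $\zeta$. A {\it segment set} is a countable union of sets of the form $S_V$ or $S_o$.
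\end{definition}

These simplices have codimension two and are polar. In particular, the definition involves no thickness of the complement. Our first theorem has no further hypotheses.

\begin{main}\label{t:JW}
Let $\Omega\subseteq\R^{d+1}$ be any domain and let $S\subseteq\d\Omega$ be a segment set. Then
\[
\limsup_{r\to0}\frac{\omega(B(\zeta,r))}{r^d}>0\quad\mbox{for $\omega$-a.e. }\zeta\in S.
\]
Consequently, $\omega|_S$ is carried by a set of $\sigma$-finite $\cH^d$-measure.
\end{main}

We say that $\Omega$ has {\it continuous boundary} if, near each boundary point and after a rotation, it is the region above the graph of a continuous function. For such a domain in $\R^3$ the whole boundary is a segment set. If $\Omega\subseteq \R^3$ is star-shaped about $o\in\Omega$, then $\d\Omega=S_o$.

\begin{corollary}\label{c:JW}
If $\Omega\subseteq\R^3$ has continuous boundary or is star-shaped, then $\omega$ is carried by a set of $\sigma$-finite $\cH^2$-measure. In particular, it has dimension at most two.
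\end{corollary}

The boundary here may have dimension three. To our knowledge the dimension bound is new even for H\"older domains.

As in the plane, an estimate in the other direction needs a topological assumption. We use the two-sided NTA condition, which the counterexamples above satisfy.

\begin{main}\label{t:Mak}
Let $\Omega\subseteq\R^{d+1}$ be a bounded two-sided NTA domain and let $S\subseteq\d\Omega$ be a segment set. There is $C$, depending only on $d$, such that for $\omega$-a.e. $\zeta\in S$,
\begin{enumerate}
\item $\liminf_{r\to0}r^{-d}\omega(B(\zeta,r))<\infty$, and
\item $\omega(B(\zeta,r))\leq r^d\varphi_C(r)$ for all sufficiently small $r$.
\end{enumerate}
\end{main}

By (2), $\omega|_S$ is absolutely continuous with respect to the Hausdorff measure with gauge $r^d\varphi_C(r)$. Together with Theorem \ref{t:JW}, this shows that $\omega|_S$ has dimension exactly $d$ unless it is zero. Part (1) gives an F. and M. Riesz theorem.

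\begin{main}\label{t:Riesz}
Let $\Omega\subseteq\R^{d+1}$ be a bounded two-sided NTA domain whose harmonic measure is carried by a segment set. (This holds if $d=2$ and $\Omega$ has continuous boundary or is star-shaped.) If the quantities in \eqref{e:tst} are finite, then $\omega$ and $\cH^d|_{\d\Omega}$ are mutually absolutely continuous.
\end{main}

The planar proofs use the fact that $\log|\grad v|$ is subharmonic when $v$ is harmonic. In higher dimensions one only knows that $|\grad v|^{(d-1)/d}$ is subharmonic \cite{SW60}, and Wolff \cite{Wol95} showed that a nonzero harmonic gradient can vanish on a boundary set of positive measure. Our main tool says that this is impossible if all but two of the components have a sign. By a {\it frame} on a bounded open set $D$ we mean smooth vector fields $e_1,\dots,e_{d-1}$ on $\R^{d+1}$ that are linearly independent at every point of $\overline D$.

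\begin{main}\label{t:unique}
Let $v$ be harmonic in a bounded open set $D\subseteq\R^{d+1}$. Suppose there is a frame on $D$ such that the functions $e_j\cdot\grad v$ are positive and harmonic in $D$. Let $Z_t$ be Brownian motion started in $D$ and let $\tau$ be its exit time. Then, almost surely, $\grad v(Z_t)$ does not tend to $0$ as $t\uparrow\tau$.
\end{main}

\begin{remark}[Sharpness]
If $W$ is a bounded domain, the harmonic measure of $W\times\R^m$ has the same null sets as the product of $\omega_W$ with Lebesgue measure. Taking $W\subseteq\R^2$ and $m=d-1$, we see that Theorem \ref{t:JW} contains Wolff's planar theorem. Cylinders over Cantor sets, and over the rectifiable planar example in \cite{Azz19}, show that exterior simplices alone do not give the conclusions of Theorems \ref{t:Mak} and \ref{t:Riesz}.

Now let $W\subseteq\R^3$ be a Wolff snowflake and $m=d-2$. Every boundary point has an exterior $(d-2)$-simplex parallel to a fixed plane, and yet the dimension of $\omega$ can be larger or smaller than $d$. So $d-1$ cannot be replaced by $d-2$. These cylinders do not have continuous boundary, and we do not address whether Corollary \ref{c:JW} has an analogue in $\R^4$.
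\end{remark}

\subsection{Outline}
In Section \ref{s:prelim} we associate monotone harmonic functions to the pieces of a segment set. In Section \ref{s:unique} we prove Theorem \ref{t:unique} by constructing an explicit function whose Laplacian is bounded above and which tends to infinity as $\grad v\to0$.

Theorem \ref{t:JW} is proved in Section \ref{s:JW}. We do not use the domain modifications of \cite{JW88,Wol93}. Instead we discard the whole complement except for the cones attached to a compact set of points of zero density. We then show that, along a set of Brownian paths of positive probability, the resulting function is at most a multiple of Green's function. The idea of controlling such quotients goes back to Na\"im \cite{Nai57}.

Theorems \ref{t:Mak} and \ref{t:Riesz} are proved in Section \ref{s:Mak}. A blow-up argument in the manner of Kenig and Toro \cite{KT06} gives a Koebe estimate. After that we follow Makarov in treating $\log|\grad v|$ as a martingale.

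\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
We write $a\lec b$ if $a\leq Cb$, and $a\sim b$ if $a\lec b\lec a$. Constants $C$ and $c$ may change from line to line. We set $\delta(q)=\dist(q,\d\Omega)$, and $|M|$ is the Hilbert--Schmidt norm of a matrix. A property holds {\it quasi-everywhere} (q.e.) if it holds off a polar set. For the differentiation and covering theorems for Radon measures, see \cite[Chapter 2]{Mat95}.

\subsection{Harmonic Measure and Brownian Motion}
The following facts can be found in \cite{AG01,Doo84}. Let $f\geq0$ be subharmonic near $\overline B(\zeta,2r)$, with $f(\zeta)=0$ and Riesz measure $\mu=\Delta f$. Then the mean of $f$ over $\d B(\zeta,r)$ equals
\begin{equation}\label{e:mean}
c_d\int_0^r\mu(B(\zeta,s))\frac{ds}{s^d},
\end{equation}
and consequently
\begin{equation}\label{e:sup}
\sup_{B(\zeta,r)}f\lec\int_0^{2r}\mu(B(\zeta,s))\frac{ds}{s^d}.
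\end{equation}

Let $U$ be bounded and open, and let $p\in U$. Green's function $G_U(p,\cdot)$ tends to zero q.e. on $\d U$. Extended by zero and corrected on a polar set, it is subharmonic off $p$, with Riesz measure $\omega_U^p$. Polar sets have harmonic measure zero, and they may be ignored in the maximum principle for bounded functions.

The measure $\omega_U^p$ is the exit distribution of Brownian motion $Z_t$ started at $p$. A path that stays in an open set $O$ from some time until it exits does so from some rational time. By the Markov property, almost sure statements about the terminal behavior of such paths may therefore be checked on Brownian motion started in $O$ and stopped on leaving $O$. We call this {\it restarting}. For example, if $B$ is an open ball, $K\subseteq B\cap\d\Omega$ and $\omega(K)>0$, then $\omega^p_{\Omega\cap B}(K)>0$ for some $p\in\Omega\cap B$.

A continuous local martingale $N$ on $[0,\tau)$ is a Brownian motion run with the clock $\langle N\rangle$ \cite[Chapter V]{RY99}. Hence, almost surely, $N_t$ does not tend to $+\infty$, and
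\begin{equation}\label{e:LIL}
\sup_{s\leq t}|N_s|\leq O(1)+2\sqrt{\langle N\rangle_t\log\log(\langle N\rangle_t+e^e)},
\end{equation}
where $O(1)$ depends on the path but not on $t$. If $N$ is positive, then it converges and $\langle N\rangle_\tau<\infty$.

\subsection{NTA Domains}
A domain is NTA if it is uniform and has exterior corkscrews. It is two-sided NTA if $\R^{d+1}\setminus\overline\Omega$ is NTA as well. Let $\Omega$ be a bounded NTA domain, and let $G$ and $\omega$ have a fixed pole. The following are due to Jerison and Kenig \cite{JK82}. Here $\zeta\in\d\Omega$, and $r$ and $\delta(q)$ are small.
\begin{enumerate}[({N}1)]
\item $\omega$ is doubling, and if $|q-\zeta|\leq L\delta(q)$, then
\[G(q)\sim_L\delta(q)^{1-d}\omega(B(\zeta,\delta(q))).\]
\item There is $\alpha>0$ such that, if $0\leq f\leq1$ is harmonic in $\Omega\cap B(\zeta,r)$ and vanishes on $\d\Omega\cap B(\zeta,r)$, then $f(q)\lec(|q-\zeta|/r)^\alpha$. Moreover, for $s<r$,
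\[s^{1-d}\omega(B(\zeta,s))\lec(s/r)^\alpha r^{1-d}\omega(B(\zeta,r)).\]
\item If $q$ is a corkscrew point for $B(\zeta,r)$ and $E\subseteq \overline B(\zeta,r)$, then $\omega^q(E)\sim\omega(E)/\omega(B(\zeta,r))$.
\item If $f$ is positive and harmonic in $\Omega\cap B(\zeta,r)$, then $f\geq c_fG$ in $\Omega$ near $\zeta$. This is a consequence of the boundary Harnack principle.
\end{enumerate}

\subsection{Monotone Harmonic Functions}

\begin{lemma}\label{l:mono}
Let $\Omega$ be any domain. Every segment set is a countable union of compact sets $K_0\subseteq\d\Omega$, each of which comes with an open ball $B\supseteq K_0$ and a frame on $4B$ such that the following holds. For every nonempty compact $K\subseteq K_0$ there are a closed set $\widehat K\supseteq K$ with $\widehat K\cap B\subseteq\Omega^c$ and a subharmonic function $v_K:4B\to[0,1]$ with these properties.
\begin{enumerate}[(a)]
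\item $v_K$ is positive and harmonic in $4B\setminus\widehat K$, and it vanishes q.e. on $\widehat K\cap 4B$.
\item The functions $e_j\cdot\grad v_K$ are harmonic and nonnegative in $4B\setminus\widehat K$, and they are positive wherever $v_K<1$.
\item If $q\notin\widehat K$ is close enough to $K$, there is $\zeta\in K$ such that
\[
v_{K_0}(q)\leq\sup\{v_{K_0}(q'):|q'-\zeta|\leq2\dist(q,\widehat K)\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $S_V$, let $e_1,\dots,e_{d-1}$ range over the bases of $V$ drawn from a countable dense subset of $V$, and put $\Phi_t(q)=q+\sum t_je_j$ for $t\in\R^{d-1}$. For $S_o$, take $o=0$, $e_1(q)=\pm q$ and $\Phi_t(q)=e^{\pm t}q$. In both cases our set is the union, over these choices and over rational $\ve>0$, of the sets
\[
\{\zeta\in\d\Omega:\Phi_{-t}\zeta\in\Omega^c\mbox{ for all }t\in[0,\ve]^{d-1}\},
\]
with the origin removed in the second case. Let $K_0$ be the intersection of one such set with $\frac12\overline B$. Here $B$ is so small that $q,\Phi_tq\in B$ implies $|t|\leq\min\{\ve,\frac12\}$, and in the second case $0\notin\overline{4B}$. Countably many such compact sets suffice.

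Write $t\geq0$ if all $t_j\geq0$. Let $\widehat K$ be the closure of $\{\Phi_{-t}\zeta:\zeta\in K,\ t\geq0\}$; taking the closure adds at most the origin. Then $\widehat K\cap B\subseteq\Omega^c$, and $\Phi_t$ maps $\widehat K^c$ into itself for $t\geq0$. Choose a closed set $A$, disjoint from $\overline{4B}$, such that $\Phi_tA\subseteq A$ for $t\geq0$ and the forward orbit of each $e_j$ from each point of $4B$ enters $A$. According to the case, $A$ is a half-space, a ball about the origin, or the complement of such a ball. With $T_E=\inf\{t>0:Z_t\in E\}$, set
\[
v_K(q)=\mathbb P_q(T_A<T_{\widehat K}).
\]
This function is subharmonic off $A$ and harmonic off $A\cup\widehat K$. It vanishes at the regular points of $\widehat K$, hence q.e. on $\widehat K$.

Each $\Phi_t$ maps Brownian motion to a time change of Brownian motion. If $t\geq0$ and a path reaches $A$ before $\widehat K$, then so does its image. Thus
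\begin{equation}\label{e:mono}
v_K\circ\Phi_t\geq v_K\quad\mbox{for }t\geq0.
\end{equation}
So the harmonic functions $e_j\cdot\grad v_K$ are nonnegative off $A\cup\widehat K$.

Let $q\in4B\setminus\widehat K$. Its forward orbit under $e_j$ stays in one component of $(A\cup\widehat K)^c$ until it reaches $\d A\setminus\widehat K$, where $v_K$ tends to $1$. By the strong maximum principle, $v_K(q)>0$. If $e_j\cdot\grad v_K$ vanishes at $q$, then it vanishes on the whole component, so $v_K$ is constant along the orbit and $v_K(q)=1$. This proves (a) and (b).

For (c), a nearest point of $\widehat K$ to $q$ lies in $B$. It therefore has the form $\Phi_{-t}\zeta$ with $\zeta\in K$, $t\geq0$ and $|t|\leq\frac12$. Then $|\Phi_tq-\zeta|\leq2\dist(q,\widehat K)$, and we apply \eqref{e:mono} to $v_{K_0}$.
\end{proof}

\section{Proof of Theorem \ref{t:unique}}\label{s:unique}

In this section constants depend only on $d$ and the frame. Let $u_j=e_j\cdot\grad v$. After replacing each $e_j$ by a fixed small multiple of $e_j+\sum_ie_i$, we may assume that $|e_j|\leq1$ and $u_i\leq2u_j$ for all $i,j$. Let $u$ be the geometric mean of the $u_j$. Set $\xi=\grad v$, which never vanishes, $M=\grad^2v$, and
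\[
x=\log\frac1{|\xi|},\qquad z=\log\frac{|\xi|}{u}\geq0,\qquad\theta=e^{-z}=\frac{u}{|\xi|},
\]
\[
a=\frac{|M|}{|\xi|},\qquad b^2=\frac1{d-1}\sum_j|\grad\log u_j|^2,\qquad E=b^2+\theta a^2 .
\]
With $\nu=\xi/|\xi|$, direct computation gives
\begin{equation}\label{e:basic}
|\grad x|=\frac{|M\nu|}{|\xi|},\quad\Delta x=2|\grad x|^2-a^2,\quad|\grad\log u|\leq b,\quad\Delta z=b^2-\Delta x .
\end{equation}
In particular, $|\grad x|\leq a$ and $|\grad x|\leq|\grad z|+b$.

The first lemma says that $x$ is almost harmonic when $\theta$ is small.

\begin{lemma}\label{l:planar}
We have
\begin{equation}\label{e:lapx}
|\Delta x|\lec\theta^2a^2+\theta ab+a\lec\theta^{1/2}E+a .
\end{equation}
Moreover, there is $\theta_0>0$ such that
\begin{equation}\label{e:a}
a\lec|\grad x|+\theta b+1\quad\mbox{wherever }\theta\leq\theta_0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix a point of $D$. Let $V$ be the span of the $e_j$ there, and let $\pi$ be the orthogonal projection onto $V$. Since the $u_j$ are comparable, $|\pi\nu|\sim\theta$. Since $\grad u_j=Me_j+O(|\xi|)$, we have $|M\pi|\lec(\theta b+1)|\xi|$.

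Let $M_0$ be the trace-free part of the compression of $M$ to the two-dimensional space $V^\perp$, extended by zero on $V$. Then $|M_0|\leq|M|$. Because $M$ is symmetric with trace zero,
\[
|M-M_0|\lec|M\pi|\lec(\theta b+1)|\xi| .
\]
The square of a trace-free symmetric $2\times2$ matrix is a multiple of the identity, so
\[
2|M_0\nu|^2=|M_0|^2(1-|\pi\nu|^2).
\]
These two displays give \eqref{e:a}. They also give
\[
|M|^2-2|M\nu|^2=|M_0|^2|\pi\nu|^2+O(|M|\,|M-M_0|),
\]
which, with \eqref{e:basic}, is the first inequality in \eqref{e:lapx}. The second holds because $\theta ab=\theta^{1/2}(\theta^{1/2}a)b$.
\end{proof}

Next we find a function of $z$ whose Laplacian controls the error in \eqref{e:lapx}.

\begin{lemma}\label{l:psi}
Define $\psi$ by $\psi(0)=0$ and $\psi'(s)=\exp(-\Lambda e^{-s})$. If $\Lambda$ is large enough, then
\begin{equation}\label{e:psi}
\Delta\psi(z)\geq cE-C(1+a).
\end{equation}
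\end{lemma}

\begin{proof}
We have $\Delta\psi(z)=\psi'(z)(\Delta z+\Lambda\theta|\grad z|^2)$ and $e^{-\Lambda}\leq\psi'(z)\leq1$. So it is enough to show that
\begin{equation}\label{e:lapz}
\Delta z\geq cE-C\theta|\grad z|^2-C(1+a).
\end{equation}

Suppose first that $\theta\leq\theta_1$, where $\theta_1\leq\theta_0$. By \eqref{e:a}, $a^2\lec|\grad z|^2+b^2+1$. By \eqref{e:basic} and \eqref{e:lapx},
\[
\Delta z-\theta a^2\geq b^2-C\theta(a^2+b^2)-Ca\geq b^2-C\theta(|\grad z|^2+b^2+1)-Ca .
\]
This gives \eqref{e:lapz} once $\theta_1$ is fixed small enough.

Now suppose $\theta>\theta_1$. Since $|\grad u_j|\lec|M|+|\xi|$, we have $b\lec a+1$. Since $M$ has trace zero, $|M\nu|^2\leq\frac d{d+1}|M|^2$; this is the inequality of Stein and Weiss \cite{SW60}. Hence, for every $\ve>0$,
\[
\Delta z\geq b^2+\frac{a^2}{d+1}-|\grad x|^2\geq\frac{a^2}{d+1}-\ve b^2-(1+\ve^{-1})|\grad z|^2 .
\]
For small $\ve$ the right side is at least $c(a^2+b^2)-C-C|\grad z|^2$. As $\theta>\theta_1$, this implies \eqref{e:lapz}.
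\end{proof}

Fix such a $\Lambda$ and let $y=x+\psi(z)$. Then $x\leq y\leq x+z$. Also, $\grad y=(1-\psi')\grad x-\psi'\grad\log u$ and $1-\psi'(z)\leq\Lambda\theta$, so
\begin{equation}\label{e:grady}
|\grad y|^2\lec E .
\end{equation}

\begin{lemma}\label{l:F}
There are constants $\kappa,x_0\geq1$ and $C_0$ such that
\[
F=\log x+\kappa\,\frac xy
\]
satisfies $\Delta F\leq C_0$ on the open set $\{x>x_0\}$.
\end{lemma}

\begin{proof}
Let $P=\kappa x/y^2$, so that $P\leq\kappa/x$. By the chain rule,
\[
\Delta F=\Big(\frac1x+\frac{\kappa\psi(z)}{y^2}\Big)\Delta x-P\Delta\psi(z)-\frac{|\grad x|^2}{x^2}-\frac{2\kappa}{y^2}\grad x\cdot\grad y+\frac{2P}y|\grad y|^2 .
\]
Below, $C$ and $c$ do not depend on $\kappa$. The coefficient of $\Delta x$ is at most $2\kappa/x$. Since $y/x\leq1+z$, it is also at most $P(1+z)^2(\kappa^{-1}+x^{-1})$. The function $(1+z)^2\theta^{1/2}$ is bounded, so by \eqref{e:lapx} the first term is at most
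\[
C\Big(\frac1\kappa+\frac1x\Big)PE+\frac{C\kappa a}x .
\]
By \eqref{e:psi}, the second term is at most $-cPE+C\kappa(1+a)/x$. By Young's inequality and \eqref{e:grady}, the sum of the last three terms is at most
\[
-\frac{|\grad x|^2}{2x^2}+\Big(\frac{2\kappa^2x^2}{y^4}+\frac{2P}y\Big)|\grad y|^2\leq-\frac{|\grad x|^2}{2x^2}+\frac{C\kappa}xPE .
\]
Choosing first $\kappa$ and then $x_0$ large, we obtain
\begin{equation}\label{e:almost}
\Delta F\leq-\frac c2PE-\frac{|\grad x|^2}{2x^2}+C\kappa\,\frac{1+a}x .
\end{equation}

It remains to absorb $a/x$. We have $a\lec|\grad x|+(\theta E)^{1/2}+1$ everywhere. This follows from \eqref{e:a} if $\theta\leq\theta_0$, and from the definition of $E$ otherwise. Also, $\theta/x^2\leq\theta(1+z)^2P\lec P$. Therefore
\[
\frac ax\lec\frac{|\grad x|}x+(PE)^{1/2}+1,
\]
and Young's inequality bounds the right side of \eqref{e:almost} by a constant.
\end{proof}

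We can now prove the theorem. Suppose that $\grad v(Z_t)\to0$ with positive probability. After restarting, the same holds for Brownian motion in $\{x>x_0\}$, whose exit time $\tau$ is almost surely finite. By It\^o's formula and Lemma \ref{l:F}, there is a continuous local martingale $N$ with
\[
\log x(Z_t)\leq F(Z_t)\leq F(Z_0)+N_t+C_0\tau\qquad\mbox{for }t<\tau .
\]
Thus $N_t\to+\infty$ with positive probability, which is impossible. \qed

\section{Proof of Theorem \ref{t:JW}}\label{s:JW}

The set where a finite measure has positive upper $d$-density has $\sigma$-finite $\cH^d$-measure \cite[Theorem 6.9]{Mat95}. So we only need to prove the first assertion.

Suppose it fails. Then for some $K_0$ and $B$ as in Lemma \ref{l:mono}, we have $\omega(B(\zeta,r))=o(r^d)$ on a subset of $K_0$ of positive harmonic measure. Let $w=v_{K_0}$ and $\mu=\Delta w$. At $\omega$-a.e. $\zeta\in K_0$ we have $w(\zeta)=0$, and the ratio $\mu(B(\zeta,r))/\omega(B(\zeta,r))$ has a finite limit. By Egorov's theorem, there is a compact set $K\subseteq K_0$ with $\omega(K)>0$ on which $w=0$ and $\mu(B(\zeta,r))=o(r^d)$ uniformly. Then \eqref{e:sup} and Lemma \ref{l:mono}(c) give
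\begin{equation}\label{e:small}
\frac{w(q)}{\dist(q,\widehat K)}\to0\quad\mbox{as }\dist(q,K)\to0,\ q\notin\widehat K .
\end{equation}

Choose $p\in\Omega\cap B$ with $\omega_U^p(K)>0$, where $U$ is the component of $\Omega\cap B$ containing $p$. Let $g=G_U(p,\cdot)$. Since $w$ is positive and harmonic in $U$, the maximum principle gives
\begin{equation}\label{e:gw}
g\lec w\quad\mbox{in $U$, outside a small ball about $p$}.
\end{equation}

Now let $v=v_K$ and $\sigma=\Delta v$. Since $v\leq1$ and $v$ tends to zero q.e. on $K$, we have $v(p)\leq1-\omega_U^p(K)<1$. Hence $v<1$ in $U$, and the functions $e_j\cdot\grad v$ are positive and harmonic there. Fix $\lambda>\sigma(K)/\omega_U^p(K)$ and consider the open set
\[
D=\{q\in U:v(q)<\lambda g(q)\},
\]
which contains $p$.

\begin{lemma}\label{l:naim}
We have $\omega_D^p(K)>0$.
\end{lemma}

\begin{proof}
The function $\lambda g-v$ tends to zero q.e. on $\d D$. On $\d D\cap U$ this holds by continuity, and on $\d D\cap\d U$ it holds because $0<\lambda g-v\leq\lambda g$ in $D$. So $\lambda g-v-\lambda G_D(p,\cdot)$ is a bounded harmonic function in $D$ that tends to zero q.e. on the boundary, and it vanishes identically. It follows that
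\[
\lambda G_D(p,\cdot)+v\geq\lambda g\quad\mbox{q.e. in }4B .
\]
The three functions here are subharmonic near $K$ and vanish at q.e. $\zeta\in K$. For such $\zeta$ and all small $r$, \eqref{e:mean} gives
\[
\int_0^r(\lambda\omega_D^p+\sigma-\lambda\omega_U^p)(B(\zeta,s))\frac{ds}{s^d}\geq0 .
\]
The derivative of $\lambda\omega_D^p+\sigma$ with respect to $\omega_U^p$ exists $\omega_U^p$-a.e. If it were less than $\lambda$ at $\zeta$, the integrand would be negative for all small $s$. So it is at least $\lambda$ at $\omega_U^p$-a.e. point of $K$. Integrating over $K$,
\[
\lambda\omega_D^p(K)+\sigma(K)\geq\lambda\omega_U^p(K)>\sigma(K).\qedhere
\]
\end{proof}

Let $q\in D$ be close to $K$. Since $v$ is positive and harmonic in $4B\setminus\widehat K$, the gradient estimate, the definition of $D$, and \eqref{e:gw} give
\[
|\grad v(q)|\lec\frac{v(q)}{\dist(q,\widehat K)}\lec\lambda\frac{w(q)}{\dist(q,\widehat K)} .
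\]
By \eqref{e:small}, $\grad v$ tends to zero along every Brownian path that leaves $D$ through $K$. These paths have positive probability by Lemma \ref{l:naim}. This contradicts Theorem \ref{t:unique}. \qed

\section{Proof of Theorems \ref{t:Mak} and \ref{t:Riesz}}\label{s:Mak}

Let $\Omega$ be a bounded two-sided NTA domain, and fix $K_0$ and $B$ as in Lemma \ref{l:mono}. Write $v=v_{K_0}$, $\sigma=\Delta v$ and $u_j=e_j\cdot\grad v$. Call a compact set $K\subseteq K_0$ {\it good} if $v=0$ on $K$ and, uniformly for $\zeta\in K$ as $r\to0$,
\begin{equation}\label{e:good}
\frac{\sigma(B(\zeta,r))}{\omega(B(\zeta,r))}=O(1)\qquad\mbox{and}\qquad\frac{\omega(B(\zeta,r)\setminus K_0)}{\omega(B(\zeta,r))}\to0 .
\end{equation}
By differentiation and Egorov's theorem, countably many good sets cover $\omega$-almost all of $K_0$. It is therefore enough to prove Theorem \ref{t:Mak} on a good set $K$. Implied constants may now depend on $\Omega$, $K_0$ and $K$, while $C_d$ depends only on $d$.

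By \eqref{e:sup}, \eqref{e:good} and (N2),
\begin{equation}\label{e:upper}
\sup_{B(\zeta,r)}v\lec r^{1-d}\omega(B(\zeta,r))\lec r^\alpha\quad\mbox{for $\zeta\in K$ and small $r$}.
\end{equation}
Let
\[
\Gamma=\{q\in\Omega:\dist(q,K)\leq L\delta(q)\}.
\]
We take $L$ so large that $\Gamma$ contains the corkscrew balls of balls centered on $K$, and, using (N2), so large that $\omega^q(K)\leq\frac12$ for $q\in\Omega\setminus\Gamma$ near $K$. The martingale $\omega^{Z_t}(K)$ tends to $1$ on almost every path that exits through $K$. So almost every such path eventually stays in $\Gamma$.

By \eqref{e:upper}, (N4) and (N1), if $\delta(q)$ is small, $\zeta\in K$ and $|q-\zeta|\leq L\delta(q)$, then
\begin{equation}\label{e:density}
\frac{v(q)}{\delta(q)}\sim\frac{\omega(B(\zeta,\delta(q)))}{\delta(q)^d}.
\end{equation}

\subsection{Part I: A Koebe estimate}

\begin{lemma}\label{l:koebe}
There is $\eta>0$ such that, if $q\in\Gamma$, $\delta(q)<\eta$, and $u_j(q)\leq\eta v(q)/\delta(q)$ for all $j$, then
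\[
|\grad v(q)|\geq\frac{v(q)}{3\delta(q)} .
\]
\end{lemma}

\begin{proof}
Suppose that $q_i$ is a counterexample for $\eta=1/i$. Let $r_i=\delta(q_i)$ and pick $\zeta_i\in K$ with $|q_i-\zeta_i|\leq Lr_i$. Set
\[
\Omega_i=\frac{\Omega-\zeta_i}{r_i},\qquad K_i=\frac{K_0-\zeta_i}{r_i},\qquad v_i(q)=\frac{v(\zeta_i+r_iq)}{v(q_i)} .
\]
Along a subsequence, the domains $\Omega_i$, their exteriors and their boundaries converge locally in Hausdorff distance to those of a domain $\Omega_\infty$. Both $\Omega_\infty$ and its exterior are unbounded NTA domains, with the same boundary \cite[Section 4]{KT06}. We may assume that $\zeta_i\to\zeta_\infty$ and that $(q_i-\zeta_i)/r_i\to q_\infty$, where $\dist(q_\infty,\d\Omega_\infty)=1$. By \eqref{e:upper}, \eqref{e:density} and doubling, $v_i\leq C_R$ on $B(0,2R)$ for large $i$. So we may also assume that $v_i\to v_\infty$ locally uniformly in $\Omega_\infty$. The limit is positive and harmonic, with
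\begin{equation}\label{e:contra}
v_\infty(q_\infty)=1\qquad\mbox{and}\qquad|\grad v_\infty(q_\infty)|\leq\tfrac13 .
\end{equation}

We claim that $v_\infty$ vanishes continuously on $\d\Omega_\infty$. Let $q\in\Omega_\infty\cap B(0,R)$. Since $v_i$ tends to zero q.e. on $K_i$, the maximum principle gives, for large $i$,
\[
v_i(q)\leq C_R\,\omega^q_{\Omega_i\cap B(0,2R)}(\d B(0,2R))+C_R\,\omega^q_{\Omega_i}(B(0,2R)\setminus K_i).
\]
The first term is $\lec_R\dist(q,\d\Omega_i)^\alpha$ by (N2). The second tends to zero by (N3), Harnack's inequality and \eqref{e:good}. This proves the claim.

The harmonic functions $e_j(\zeta_\infty)\cdot\grad v_\infty$ are nonnegative and vanish at $q_\infty$, so they vanish identically. Thus $v_\infty$ is constant along segments in $\Omega_\infty$ parallel to the span $V$ of the $e_j(\zeta_\infty)$. By the claim, such segments cannot reach the boundary. Hence $\Omega_\infty=W\times V$ for a domain $W$ in the plane $V^\perp$, and $v_\infty$ is a function on $W$.

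The domain $W$ is uniform and unbounded, and its complement is connected and unbounded. So $W$ is a simply connected uniform domain, that is, a quasidisk \cite{GH12}, and its boundary is a Jordan curve through $\infty$. Let $f$ be a conformal map of $W$ onto the upper half-plane that fixes $\infty$. Then $v_\infty\circ f^{-1}$ is positive, harmonic and zero on $\R$, so $v_\infty$ is a multiple of $\operatorname{Im}f$. Koebe's one-quarter theorem now gives $|\grad v_\infty|\geq v_\infty/(2\dist(\cdot,\d W))$. This contradicts \eqref{e:contra}.
\end{proof}

\subsection{Part II: Estimates along Brownian paths}

\begin{lemma}\label{l:paths}
There is $C_1$, depending only on $d$, such that for almost every Brownian path that leaves $\Omega$ through $K$,
\[
\liminf_{t\uparrow\tau}\frac{v(Z_t)}{\delta(Z_t)}<\infty,\qquad\mbox{and}\qquad\frac{v(Z_t)}{\delta(Z_t)}\leq\varphi_{C_1}(\delta(Z_t))\ \mbox{ for $t$ near $\tau$}.
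\]
\end{lemma}

\begin{proof}
By (N1), the integral of $G/\delta$ over $\{\delta\sim2^{-k}\}$ is $\lec2^{-k}$ for large $k$. Hence $G/\delta$ is integrable in $\Omega$, and $\int_0^\tau\delta(Z_t)^{-1}dt<\infty$ almost surely.

By \eqref{e:upper}, $v(Z_t)\to0$ on the paths in question. After restarting, we may therefore assume that $Z$ runs in $\{q\in\Omega\cap B:v(q)<1\}$, where the $u_j$ are positive and harmonic. Each $u_j(Z_t)$ is then a positive local martingale, so it is bounded and has finite quadratic variation. With $J=\sum|\grad u_j|$, we thus have
\begin{equation}\label{e:finite}
\int_0^\tau(J^2+1+\delta^{-1})(Z_t)\,dt<\infty .
\end{equation}
It suffices to treat, for each fixed $m$, the paths on which all $u_j\leq m$. Let $X=\log|\grad v|$ and
\[
H=\{X\geq X_0\}\cap\{\max_ju_j\leq m\},
\]
where $X_0>0$ is large depending on $m$ and $\eta$.

We use the notation of Section \ref{s:unique}, where $x=-X$. On $H$ we have $\theta\lec me^{-X}$, so $\theta\leq\theta_0$ if $X_0$ is large, and $\theta b\lec e^{-X}J$. By Lemma \ref{l:planar},
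\[
|\Delta X|\lec_m e^{-2X}a^2+J^2+a\lec e^{-2X}|\grad X|^2+J^2+1+a .
\]
Let $Y=X-e^{-X}$. If $X_0$ is large enough, then on $H$,
\begin{equation}\label{e:Y}
\Delta Y=(1+e^{-X})\Delta X-e^{-X}|\grad X|^2\leq C_m(J^2+1+a),\qquad|\grad Y|\leq2a .
\end{equation}

Near $K$ we have $|\grad v|\leq C_dv/\delta$ and $|\grad^2v|\leq C_dv/\delta^2$. So for large $X_0$ we have $v/\delta\geq\max\{1,m/\eta\}$ on $H$ near $K$. Lemma \ref{l:koebe} then gives
\begin{equation}\label{e:aH}
a\leq\frac{3C_d}\delta\leq9C_d|\grad\log v|\quad\mbox{on $H\cap\Gamma$ near $K$}.
\end{equation}
The same lemma shows that along our paths, for $t$ near $\tau$,
\begin{equation}\label{e:vX}
\frac v\delta\leq\max\Big\{\frac m\eta,\ 3e^X\Big\}.
\end{equation}

Define
\[
N_t=\int_0^t(\mathbf 1_H\grad Y)(Z_s)\cdot dZ_s\qquad\mbox{and}\qquad I_t=\int_0^t|\grad\log v|^2(Z_s)\,ds .
\]
Suppose that $X(Z_t)>X_0$. Let $s(t)$ be the last time before $t$ at which $X=X_0$, or $0$ if there is none. The path lies in $H$ during $[s(t),t]$, and it eventually stays in $\Gamma$. So It\^o's formula, \eqref{e:Y}, \eqref{e:aH} and \eqref{e:finite} give
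\begin{equation}\label{e:XN}
X(Z_t)\leq O(1)+N_t-N_{s(t)} .
\end{equation}
If $X(Z_t)\to\infty$, then $s(t)$ is eventually constant, so $N_t\to\infty$. This has probability zero. Together with \eqref{e:vX}, this proves the first assertion.

For the second, note that $\log v(Z_t)+I_t/2$ is a local martingale with quadratic variation $I_t$. Since $v(Z_t)\to0$, \eqref{e:LIL} shows that $I_t\to\infty$ and
\[
I_t=(2+o(1))\log\frac1{v(Z_t)} .
\]
By \eqref{e:Y} and \eqref{e:aH}, $\langle N\rangle_t\leq O(1)+C_dI_t$. Suppose that $t$ is near $\tau$ and $X(Z_t)>X_0$. Then $v\geq\delta$ at $Z_t$, and so $\langle N\rangle_t\leq C_d\log(1/\delta(Z_t))$. The second assertion now follows from \eqref{e:vX}, \eqref{e:XN} and \eqref{e:LIL}. The terms that are bounded along the path are absorbed by increasing $C_1$ by one, since $\delta(Z_t)\to0$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{t:Mak}]
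Suppose that (1) fails on a subset of $K$ of positive measure. Compact subsets of good sets are good. So by Egorov's theorem we may assume that $\omega(K)>0$ and $r^{-d}\omega(B(\zeta,r))\to\infty$ uniformly on $K$. By \eqref{e:density}, $v/\delta\to\infty$ along almost every path that exits through $K$. This contradicts Lemma \ref{l:paths}.

We prove (2) with $C=2C_1$. Let $K'$ be the set of points of $K$ at which it fails, and let $\rho>0$ be small. By the Vitali covering theorem, $\omega$-almost all of $K'$ is covered by disjoint closed balls $B_i$, centered on $K'$ and of radii $r_i<\rho$, such that $\omega(B_i)>r_i^d\varphi_{2C_1}(r_i)$. Let $B_i'\subseteq B_i\cap\Omega$ be a corkscrew ball with center $q_i$. By \eqref{e:density} and doubling, if $\rho$ is small, then
\begin{equation}\label{e:bad}
\delta<\rho\qquad\mbox{and}\qquad v/\delta>\varphi_{C_1}(\delta)
\end{equation}
on each $B_i'$.

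By the maximum principle and (N1), Brownian motion from the pole hits $B_i'$ before leaving $\Omega$ with probability $\gec r_i^{d-1}G(q_i)\sim\omega(B_i)$. By the strong Markov property and (N3), it hits $B_i'$ and then exits through $K\cap B_i$ with probability $\gec\omega(K\cap B_i)$. These events are disjoint for different $i$. Summing,
\[
\omega(K')\lec\mathbb P\big(Z_\tau\in K\mbox{ and \eqref{e:bad} holds at $Z_t$ for some }t<\tau\big).
\]
By Lemma \ref{l:paths}, the right side tends to zero with $\rho$. Hence $\omega(K')=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Riesz}]
Since $\Omega$ has interior and exterior corkscrews, $\cH^d(\d\Omega\cap B(\zeta,r))\gec r^d$ for $\zeta\in\d\Omega$ and small $r$. By Theorem \ref{t:Mak}(1), the lower derivative of $\omega$ with respect to the finite measure $\cH^d|_{\d\Omega}$ is therefore finite $\omega$-a.e. This implies $\omega\ll\cH^d|_{\d\Omega}$ \cite[Theorem 2.12]{Mat95}. The reverse relation holds for every NTA domain with $\cH^d(\d\Omega)<\infty$, by \cite{Bad12}.
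\end{proof}

\begin{thebibliography}{AMT17}

\bibitem[AG01]{AG01} D.~H. Armitage and S.~J. Gardiner. {\em Classical potential theory}. Springer, London, 2001.

\bibitem[Azz19]{Azz19} J.~Azzam. Harmonic measure and the analyst's traveling salesman theorem. arXiv:1905.09057, 2019.

\bibitem[AMT17]{AMT17} J.~Azzam, M.~Mourgoglou, and X.~Tolsa. Singular sets for harmonic measure on locally flat domains with locally finite surface measure. {\em Int. Math. Res. Not.}, (12):3751--3773, 2017.

\bibitem[AS18]{AS18} J.~Azzam and R.~Schul. An analyst's traveling salesman theorem for sets of dimension larger than one. {\em Math. Ann.}, 370:1389--1476, 2018.

\bibitem[Bad12]{Bad12} M.~Badger. Null sets of harmonic measure on NTA domains: Lipschitz approximation revisited. {\em Math. Z.}, 270:241--262, 2012.

\bibitem[BJ26]{BJ26} M.~Badger and R.~Jain. Universal dimension drop for harmonic measure. arXiv:2612.15393, 2026.

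\bibitem[Bou87]{Bou87} J.~Bourgain. On the Hausdorff dimension of harmonic measure in higher dimension. {\em Invent. Math.}, 87:477--483, 1987.

\bibitem[CS26]{CS26} Colbrook and Sadeghi. A dimension-independent gap for harmonic measure. arXiv:2612.11001, 2026.

\bibitem[Dah77]{Dah77} B.~E.~J. Dahlberg. Estimates of harmonic measure. {\em Arch. Rational Mech. Anal.}, 65:275--288, 1977.

\bibitem[DJ90]{DJ90} G.~David and D.~Jerison. Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals. {\em Indiana Univ. Math. J.}, 39:831--845, 1990.

\bibitem[Doo84]{Doo84} J.~L. Doob. {\em Classical potential theory and its probabilistic counterpart}. Springer, New York, 1984.

\bibitem[GM05]{GM} J.~B. Garnett and D.~E. Marshall. {\em Harmonic measure}. Cambridge University Press, 2005.

\bibitem[GH12]{GH12} F.~W. Gehring and K.~Hag. {\em The ubiquitous quasidisk}. American Mathematical Society, 2012.

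\bibitem[JK82]{JK82} D.~Jerison and C.~E. Kenig. Boundary behavior of harmonic functions in nontangentially accessible domains. {\em Adv. Math.}, 46:80--147, 1982.

\bibitem[JW88]{JW88} P.~W. Jones and T.~H. Wolff. Hausdorff dimension of harmonic measures in the plane. {\em Acta Math.}, 161:131--144, 1988.

\bibitem[KT06]{KT06} C.~E. Kenig and T.~Toro. Free boundary regularity below the continuous threshold: 2-phase problems. {\em J. Reine Angew. Math.}, 596:1--44, 2006.

\bibitem[LVV05]{LVV05} J.~L. Lewis, G.~C. Verchota, and A.~L. Vogel. Wolff snowflakes. {\em Pacific J. Math.}, 218:139--166, 2005.

\bibitem[Mak85]{Mak85} N.~G. Makarov. On the distortion of boundary sets under conformal mappings. {\em Proc. London Math. Soc.}, 51:369--384, 1985.

\bibitem[Mat95]{Mat95} P.~Mattila. {\em Geometry of sets and measures in Euclidean spaces}. Cambridge University Press, 1995.

\bibitem[Na\"i57]{Nai57} L.~Na\"im. Sur le r\^ole de la fronti\`ere de R.~S. Martin dans la th\'eorie du potentiel. {\em Ann. Inst. Fourier}, 7:183--281, 1957.

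\bibitem[RY99]{RY99} D.~Revuz and M.~Yor. {\em Continuous martingales and Brownian motion}. Springer, Berlin, third edition, 1999.

\bibitem[Sem90]{Sem90} S.~Semmes. Analysis vs. geometry on a class of rectifiable hypersurfaces in $\R^n$. {\em Indiana Univ. Math. J.}, 39:1005--1035, 1990.

\bibitem[SW60]{SW60} E.~M. Stein and G.~Weiss. On the theory of harmonic functions of several variables. I. {\em Acta Math.}, 103:25--62, 1960.

\bibitem[Wol93]{Wol93} T.~H. Wolff. Plane harmonic measures live on sets of $\sigma$-finite length. {\em Ark. Mat.}, 31:137--172, 1993.

\bibitem[Wol95]{Wol95} T.~H. Wolff. Counterexamples with harmonic gradients in $\R^3$. In {\em Essays on Fourier analysis in honor of Elias M. Stein}, pages 321--384. Princeton University Press, 1995.

\end{thebibliography}
\end{document}
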